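\documentclass[a4paper,11pt,headings=small]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\supp}{supp}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fb}{\mathfrak{b}}
\newtheorem{mthm}{Theorem}
\renewcommand*{\themthm}{\Alph{mthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\begin{document}
\title{The Limiting Critical Exponent of Infinitely Generated Veech Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace*{-4em}

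\begin{abstract}\small
To every non-arithmetic Veech surface $X$ we attach a number $\delta_X$, the exponent of a Poincaré series weighted by Galois conjugates. For quadratic trace fields we prove that $\delta_X$ is both the infimum and the limit of the critical exponents of the infinitely generated Veech groups which Hubert and Schmidt construct from $X$. A corresponding statement holds in every degree. We bound $\delta_X$ from below by Lyapunov exponents. For the L-shaped surfaces this raises Lehnert's lower bound from $\frac12$ to $0.908$. We also obtain infinitely generated Veech groups with cubic trace field, and we prove Lehnert's finiteness conjecture for orbits of connection points.
\end{abstract}
\tableofcontents

\addsec{Introduction}
The derivatives of the orientation-preserving affine homeomorphisms of a compact translation surface $X$ form a Fuchsian group, the \emph{Veech group} $\SL(X)$. If it is a lattice, $X$ is a \emph{Veech surface}. The \emph{critical exponent} of a Fuchsian group is the abscissa of convergence of $\sum_\gamma\|\gamma\|^{-2s}$. It equals $1$ for lattices and is at most $\frac12$ for elementary groups.

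Let $X$ be a Veech surface, let $\SL(X;P)$ be the stabilizer of a point $P$, and write $\delta(P)$ for its critical exponent. Hubert and Schmidt (\cite{HS}) showed that $\SL(X;P)$ is infinitely generated if $P$ is \emph{non-periodic} (its orbit is infinite) and a \emph{connection point} (every separatrix through $P$ extends to a saddle connection). Coverings of $X$ ramified over $P$ and the singularities have Veech groups commensurable to $\SL(X;P)$, and hence critical exponent $\delta(P)$.

Lehnert (\cite{Leh}) proved $\frac12<\delta(P)<1$ for these points on the primitive L-shaped surfaces of genus $2$, and raised the question how $\delta(P)$ depends on $P$. Solan (\cite{Sol}) then proved that every non-lattice Veech group in genus $g$ has critical exponent at most $1-\eps_g$, with no estimate for $\eps_g>0$. He asked for the least $a_g$ such that, for each $\eps>0$, only finitely many non-closed $\SL_2(\RR)$-orbits have critical exponent at least $a_g+\eps$. We determine the corresponding threshold for the points of a given Veech surface.

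Suppose that the trace field $K$ of $X$ has degree $d\ge2$, and normalize $X$ so that its saddle connection vectors lie in $K^2$. A point is \emph{rational} if its position relative to the singularities lies in $K^2$. Let $\gamma=\gamma^{(1)},\dots,\gamma^{(d)}$ be the Galois conjugates of $\gamma\in\SL(X)$, and let $1=\lambda_1,\dots,\lambda_d$ be the associated Lyapunov exponents. Set $\lambda(X)=\lambda_2+\dots+\lambda_d$ and
\[
\delta_X=\inf\Bigl\{s>\tfrac12 \Bigm| \sum_{\gamma\in\SL(X)}\frac{1}{\|\gamma\|^{2s}\,\|\gamma^{(2)}\|\cdots\|\gamma^{(d)}\|}<\infty\Bigr\}.
\]

\begin{mthm}\label{thmA}
Let $X$ be a Veech surface whose trace field is not $\QQ$.
\begin{itemize}
\item[a)] Every rational point $P$ satisfies $\max\{\frac12,\delta(P)\}\ge\delta_X$.
\item[b)] For every $\eps>0$, the points $P\in X$ with $\delta(P)>\delta_X+\eps$ form finitely many orbits.
\item[c)] If $\lambda(X)<1$, then $\delta_X\ge\frac12\bigl(1+\sqrt{1-\lambda(X)}\bigr)$.
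\end{itemize}
\end{mthm}

For $d=2$ the condition $\lambda(X)<1$ always holds, and the connection points are the non-singular rational points (\cite{HS}, \cite{McM}). If $N(P)$ denotes the denominator of a connection point, we therefore have
\[
\delta_X=\inf_P\delta(P)=\lim_{N(P)\to\infty}\delta(P).
\]
So $\delta_X$ is the optimal lower bound and also the optimal asymptotic upper bound. It is smaller than $1$ by the theorems of Lehnert and Solan. The values of $\lambda_2$ collected in Section 1 of \cite{MZ} give the following bounds for \emph{all} connection points.
\begin{center}
\begin{tabular}{c|c|c|c}
$X$ & L-shaped, genus $2$ & regular decagon & the two Prym families\\\hline
$\lambda(X)$ & $1/3$ & $1/2$ & $1/5$ and $1/7$\\
$\delta(P)>$ & $0.908$ & $0.853$ & $0.947$ and $0.962$
\end{tabular}
\end{center}
Double coverings of the L-shaped surfaces show that $a_4>0.908$ in Solan's question. We do not decide whether $\delta(P)=\delta_X$ for any individual point, we obtain no rate of convergence, and we do not treat the infinitely generated groups of McMullen (\cite{McM}).

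For $d\ge3$ no non-periodic connection point seems to be known (\cite{Bou}). Our second result replaces the connection property by a condition on $\lambda(X)$.

\begin{mthm}\label{thmB}
Let $X$ be a Veech surface whose trace field has degree $d\ge2$.
\begin{itemize}
\item[a)] If $\lambda(X)<1$, the stabilizer of every non-periodic rational point is infinitely generated and of the first kind.
\item[b)] If $d=2$, the rational points of a fixed denominator form finitely many orbits.
\end{itemize}
\end{mthm}

Only finitely many points of $X$ are periodic (\cite{GHS}). Part a) applies to the double heptagon, where $d=3$ and $\lambda(X)=\frac35+\frac15$ (\cite{BM}); the resulting groups have critical exponent above $0.723$. Part b) was conjectured in \cite{Leh} for the L-shaped surfaces and proved there for discriminant $8$.

Theorem \ref{thmB} is proved in Section \ref{s:orbits}, and the proof of Theorem \ref{thmA} is completed in Section \ref{s:main}. Its hard part is b), which rests on a bound for the norms of averaging operators on Schreier graphs (Section \ref{s:schreier}). Sections \ref{s:aff} and \ref{s:plane} supply the measure-theoretic tools. Parts a) and c) are proved in Section \ref{s:lower}, after the background in Section \ref{s:back}.

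Several ideas are borrowed. The size of the conjugates of a point is a variant of Lehnert's complexity. The use of $|w|^{-1}$ as a contracted function goes back to \cite{EMM}, and directions of small differences are used in a related way in \cite{Io}. For other arguments deriving absolute continuity from transversality or Fourier estimates, see \cite{Ts} and \cite{BEFR}. We also adapt Sinkhorn's scaling (\cite{Si}) and the proof of Ruelle's inequality (\cite{Ru}).

\section{Background on Veech Surfaces and Galois Conjugates}\label{s:back}
\subsection{Known Facts}
Put $\Gamma=\Aff(X)$ and let $\Gamma_P$ be the stabilizer of $P$. The group $\Gamma$ acts on $\RR^2$ and $\HH$ through the derivative, whose finite kernel does not affect any exponent. Let $\rho$ be the hyperbolic metric, $o=i$, and $\ell(g)=\rho(o,go)=2\log\|g\|$. We use three facts.

\begin{itemize}
\item[(F1)] The field $K$ is totally real (\cite{HL}). After a linear change of coordinates all saddle connection vectors lie in $K^2$ and $\SL(X)\subset\SL_2(K)$ (\cite{McM}, Section 9).
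\item[(F2)] For $2\le j\le d$ there is a holomorphic or antiholomorphic map $\varphi_j:\HH\to\HH$, not an isometry, with $\varphi_j\circ\gamma=\gamma^{(j)}\circ\varphi_j$ for all $\gamma\in\Gamma$ (\cite{Mo}).
\item[(F3)] The exponent $\lambda_j$ is the mean of $\|\varphi_j'\|^2$ over $\Gamma\backslash\HH$, the norm being hyperbolic (\cite{BM}; see also \cite{MZ}, Section 1). By the geometric form of Oseledets' theorem (\cite{Kai}), for almost every unit speed ray $c$ from $o$ the path $\varphi_j(c(t))$ stays within $o(t)$ of a geodesic of speed $\lambda_j$.
\end{itemize}
By the Schwarz--Pick lemma $\|\varphi_j'\|<1$ everywhere. Hence $\lambda_j<1$ and $\|\gamma^{(j)}\|\le C\|\gamma\|$.

\subsection{Coordinates}
Let $\Lambda\subset K^2$ be the group generated by the saddle connection vectors. It is finitely generated and $\Gamma$-invariant. Its $\QQ$-span is stable under the scalars $\gamma+\gamma^{-1}=\operatorname{tr}\gamma$, so it equals $K^2$. Thus $t\mapsto(t^{(1)},\dots,t^{(d)})$ embeds $\Lambda$ as a lattice in $(\RR^2)^d$.

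The holonomy of a path from a singularity to $x$ defines an equivariant map $\hol:X\to\RR^2/\Lambda$. A point $P$ is rational if $\hol(P)\in K^2/\Lambda$. Its \emph{denominator} $N(P)$ is the order of $\hol(P)$ and is constant on orbits.

Triangulate $X$ by saddle connections and place the triangles disjointly in the plane, with vertices in $\Lambda$. Choosing one copy of each edge and vertex gives a Borel injection $\iota:X\to\RR^2$ with bounded image which lifts $\hol$. Define $t(\gamma,x)\in\Lambda$ by
\begin{equation}\label{e:coc}
\iota(\gamma x)=\gamma\iota(x)+t(\gamma,x).
\end{equation}

\begin{lem}\label{l:coord}
We have $|t(\gamma,x)^{(j)}|\le C\|\gamma\|$ for all $j$. In particular $t(\gamma,\cdot)$ takes finitely many values. If $P$ is rational and $M_2,\dots,M_d\ge1$, then at most $C_P\prod_jM_j^2$ points $Q\in\Gamma P$ satisfy $|\iota(Q)^{(j)}|\le M_j$ for all $j\ge2$.
\end{lem}
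\begin{proof}
Join a vertex $p$ of the planar triangle containing $\iota(x)$ to $\iota(x)$. The $\gamma$-image of this segment in $X$ has length $O(\|\gamma\|)$. It is therefore homotopic to a path of $O(\|\gamma\|)$ edges followed by the segment from a vertex $p'$ to $\iota(\gamma x)$. So $t(\gamma,x)$ is $p'-\gamma p$ minus a sum of $O(\|\gamma\|)$ edge vectors, and we take conjugates. For the last claim, count the points of the lattice $N(P)^{-1}\Lambda$ in a box.
\end{proof}

\subsection{Two Estimates for Poincaré Series}
Put $e_s(\gamma)=\|\gamma\|^{-2s}=e^{-s\ell(\gamma)}$. For $\mu:\Gamma\to[0,\infty)$ let
\[
\theta(\mu)=\sup_{w\ne0}\sum_\gamma\mu(\gamma)\,p_\gamma(w),\qquad\text{where } p_\gamma(w)=\frac{|w|}{|\gamma w|}.
\]
Note that $\theta(\mu^{*n})\le\theta(\mu)^n$ and $p_\gamma(w)\,p_{\gamma^{-1}}(\gamma w)=1$.

\begin{lem}\label{l:conv}
Let $s>s'>\frac12$. Then $\theta(e_s)<\infty$, and there is a $C_0$ with $e_s^{*n}\le C_0^n\,e_{s'}$ for all $n\ge1$.
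\end{lem}
\begin{proof}
By discreteness the sums are bounded by multiples of the corresponding integrals. The mean of $p_g(w)$ over $\{\ell(g)=r\}$ is $O((1+r)e^{-r/2})$ and the volume element is $O(e^r)\,dr$. This gives the first claim. For the second, use Fermi coordinates $(a,h)$ along the geodesic from $o$ to $\gamma o$:
\[
e_s*e_{s'}(\gamma)\le C\iint e^{-s(|a|+|h|)-s'(|\ell(\gamma)-a|+|h|)}\cosh h\,da\,dh\le C_0\,e_{s'}(\gamma).
\]
Now use $e_s\le e_{s'}$ and induction.
\end{proof}

\section{Lower Bounds for the Critical Exponent}\label{s:lower}
The first bound comes from the pigeonhole principle: words with small conjugates can move $P$ to only few points.

\begin{prop}\label{p:lower}
If $P$ is rational, then $\delta_X\le\max\{\frac12,\delta(P)\}$.
\end{prop}
\begin{proof}
Let $s>s'>\max\{\frac12,\delta(P)\}$. For $T,M_2,\dots,M_d\ge1$ put $M=\prod_jM_j$ and
\[
E=\{\gamma\in\Gamma\mid\|\gamma\|\le T,\ \|\gamma^{(j)}\|\le M_j\text{ for }j\ge2\}.
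\]
This set is finite and symmetric. By \eqref{e:coc}, points $Q\in E^nP$ satisfy $|\iota(Q)^{(j)}|\le CnM_j^n$, with $C$ independent of $n$. By Lemma \ref{l:coord} there are at most $C'n^{2d}M^{2n}$ of them. We count pairs of words of length $n$ that send $P$ to the same point. The Cauchy--Schwarz inequality, the bound $\one_E\le T^{2s}e_s$ and Lemma \ref{l:conv} give
\[
\frac{|E|^{2n}}{C'n^{2d}M^{2n}}\le\sum_{\gamma\in\Gamma_P}\one_E^{*2n}(\gamma)\le(C_0T^{2s})^{2n}\sum_{\gamma\in\Gamma_P}e_{s'}(\gamma).
\]
The last sum is finite, so $n\to\infty$ yields $|E|\le C_0T^{2s}M$. Now split the series defining $\delta_X$ according to the dyadic sizes $T,M_2,\dots,M_d$ of the $d$ norms. Since $M_j\le CT$, there are $O((1+\log T)^{d-1})$ pieces for each $T$. Hence the series converges at every exponent larger than $s$.
\end{proof}

The second bound comes from a test function on $\Gamma\backslash\HH^d$.

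\begin{prop}\label{p:lyap}
Suppose that $\lambda(X)<1$ and $\frac12<s<\frac12(1+\sqrt{1-\lambda(X)})$. Then there is an $M$ such that the sum of $e_s(\gamma)$ over all $\gamma$ with $\max_{j\ge2}\|\gamma^{(j)}\|\le M$ diverges. In particular $\delta_X\ge s$.
\end{prop}
\begin{proof}
The assumption says $s(1-s)>\lambda(X)/4$. Choose a smooth, compactly supported radial function $\chi$ on $\HH$ with $\int\chi^2=1$ and $\int|\nabla\chi|^2$ close to $\frac14$, the bottom of the spectrum of $\HH$. Let $\chi_q$ be its translate with center $q$. Choose a smooth $\Gamma$-invariant $a:\HH\to[0,1]$, compactly supported modulo $\Gamma$, which is close to $1$ in the Sobolev space $H^1(\Gamma\backslash\HH)$. Then
\[
F(\tau,\tau_2,\dots,\tau_d)=a(\tau)\prod_{j\ge2}\chi_{\varphi_j(\tau)}(\tau_j)
\]
is a smooth function of compact support on $\Gamma\backslash\HH^d$. The maps $\varphi_j$ are conformal, so
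\[
\int|\nabla_\tau F|^2\,d\tau_2\cdots d\tau_d=|\nabla a|^2+a^2\sum_{j\ge2}\|\varphi_j'\|^2\int|\nabla\chi|^2 .
\]
The mixed terms vanish because $\int\chi_q^2$ does not depend on $q$. By (F3) we can thus arrange $\|\nabla_\tau F\|^2\le s(1-s)\|F\|^2$.

The heat semigroup $e^{t\Delta}$ in the variable $\tau$ is self-adjoint on $L^2(\Gamma\backslash\HH^d)$. Jensen's inequality for the spectral measure of $F$ gives $\langle e^{t\Delta}F,F\rangle\ge e^{-s(1-s)t}\|F\|^2$. The kernel $G_s$ of $\int_0^\infty e^{s(1-s)t}e^{t\Delta}dt$ on $\HH$ is the Green function, which is locally integrable and $O(e^{-s\rho})$ at infinity. Take compact sets $B\subset\HH$ and $B'\subset\HH^{d-1}$ with $\supp F\subset\Gamma(B\times B')$. Unfolding gives
\[
\infty=\int_0^\infty e^{s(1-s)t}\langle e^{t\Delta}F,F\rangle\,dt\le C\sum_{\gamma}\operatorname{vol}(B'\cap\gamma B')\int_B\int_{\gamma B}G_s\le C'\sum_{B'\cap\gamma B'\ne\emptyset}e_s(\gamma).\qedhere
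\]
\end{proof}

\section{The Affinity of Measures}\label{s:aff}
The \emph{affinity} of two finite measures is $\cA(\alpha,\alpha')=\int\sqrt{d\alpha\,d\alpha'}$. It vanishes if they are mutually singular, and it equals
\[
\inf_{h>0}\ \frac12\Bigl(\int h\,d\alpha+\int h^{-1}d\alpha'\Bigr).
\]
On a compact metric space continuous $h$ suffice. Hence the affinity does not decrease under push-forward, and on such a space it is upper semicontinuous for weak convergence.

A \emph{weight} is a finitely supported symmetric function $\mu:\Gamma\to[0,\infty)$. For a measure $\alpha$ of finite mass $|\alpha|$ on a Borel $\Gamma$-space put
\[
\cA_\mu(\alpha)=\sum_\gamma\mu(\gamma)\,\cA(\gamma_*\alpha,\alpha).
\]
This quantity is additive over $\Gamma$-invariant partitions. For a unitary representation $\pi$ write $\pi(\mu)=\sum\mu(\gamma)\pi(\gamma)$. If $\pi$ is the Koopman representation of a quasi-invariant measure $\nu_0$ and $f\ge0$, then $\cA_\mu(f^2\nu_0)=\langle\pi(\mu)f,f\rangle$. The supremum over unit vectors $f\ge0$ is $\|\pi(\mu)\|$.

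Let $\pi_X$ be the representation of $\Gamma$ on $L^2(\HH^{d-1})$ given by $(\gamma^{(2)},\dots,\gamma^{(d)})$, and put
\[
\fb(\mu)=\max\{\theta(\mu),\|\pi_X(\mu)\|\}.
\]
The next two lemmata account for the two terms.

\begin{lem}\label{l:vector}
Suppose that $\alpha$ is concentrated on $E$, and that $w:E\to\RR^2-\{0\}$ is a Borel map with $w(\gamma z)=\gamma w(z)$ whenever $z,\gamma z\in E$ and $\gamma\in\supp\mu$. Then $\cA_\mu(\alpha)\le\theta(\mu)|\alpha|$.
\end{lem}
\begin{proof}
The geometric mean of $\alpha$ and $\gamma^{-1}_*\alpha$ lives on $E\cap\gamma^{-1}E$, where $p_\gamma(w(z))\,p_{\gamma^{-1}}(w(\gamma z))=1$. Hence $\cA(\gamma_*\alpha,\alpha)\le\frac12\int(p_\gamma+p_{\gamma^{-1}})\circ w\,d\alpha$. Now sum over $\gamma$.
\end{proof}

For $\xi\in\PP^1(\RR)$ let $k_\xi$ be the rotation by an angle in $[0,\pi)$ that takes the horizontal line to $\xi$. For $g$ in a finite subset of $\SL_2(\RR)$, the elements $k_{g\xi}^{-1}gk_\xi$ lie in a compact subset of the upper triangular group, which is amenable. Take an almost invariant density on that group (Reiter's condition) and convolve it on the right with a density on $\SL_2(\RR)$. Given $\eps>0$, this produces an absolutely continuous probability measure $\vartheta$ on $\SL_2(\RR)$ whose translates $\vartheta_\xi=(k_\xi)_*\vartheta$ satisfy
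\begin{equation}\label{e:reiter}
\|g_*\vartheta_\xi-\vartheta_{g\xi}\|\le\eps\qquad\text{for all }\xi\text{ and all }g\text{ in the finite set.}
\end{equation}
We combine this with the following observation. Suppose that $\tilde\alpha=\int\zeta_z\,d\alpha(z)$ is a lift of $\alpha$ to an extension of the $\Gamma$-space, where $\zeta_z$ is a probability measure on the fiber over $z$. If $\|\gamma_*\zeta_z-\zeta_{\gamma z}\|\le\eps$ for all $z$ and all $\gamma\in\supp\mu$, then computing the affinity fiber by fiber gives
\begin{equation}\label{e:lift}
\cA_\mu(\tilde\alpha)\ge(1-\eps)\cA_\mu(\alpha).
\end{equation}

\begin{lem}\label{l:proj}
Let $\Gamma$ act on $\PP^1(\RR)^{d-1}$ by $(\gamma^{(2)},\dots,\gamma^{(d)})$. Every finite measure $\alpha$ on this space satisfies $\cA_\mu(\alpha)\le\|\pi_X(\mu)\|\,|\alpha|$.
\end{lem}
\begin{proof}
Lift $\alpha$ to $\PP^1(\RR)^{d-1}\times\HH^{d-1}$, using the product of the images of the $\vartheta_{\xi_j}$ under $g\mapsto go$. Then project to $\HH^{d-1}$. The result is absolutely continuous, and by \eqref{e:reiter} and \eqref{e:lift} the loss in $\cA_\mu$ is arbitrarily small.
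\end{proof}

\section{A Criterion for Absolute Continuity}\label{s:plane}
In this section $B$ is a euclidean space, possibly a point. A countable group acts on $B\times\RR^2$ by homeomorphisms $a(b,u)=(ab,\gamma_au+t_a)$ with $\gamma_a\in\SL_2(\RR)$, and we write $p_a=p_{\gamma_a}$. Let $\nu=\int\nu_b\,dm(b)$ be a probability measure for which $u$ is bounded, with marginal $m$ on $B$ and conditional measures $\nu_b$ on $\RR^2$.

\begin{defi}
An \emph{$\eps$-system} for $\nu$ is a family of Borel functions $q_a\ge0$, indexed by a finite symmetric set of group elements, such that
\begin{itemize}
\item[(i)] $a_*(q_a\nu)=q_{a^{-1}}\nu$,
\item[(ii)] $\sum_aq_a\le1$ and $\sum_a\int q_a\,d\nu\ge1-\eps$,
\item[(iii)] $\sum_aq_a(z)\,p_a(w)\le\eps$ for all $z$ and all $w\ne0$.
\end{itemize}
\end{defi}

Let $B_a=\{b\mid\int q_a\,d\nu_b>0\}$. By (i), $a$ is a non-singular isomorphism from $(B_a,m)$ to $(B_{a^{-1}},m)$. Let $J_a$ be its Jacobian. Then for almost all $b\in B_a$
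\begin{equation}\label{e:fiber}
a_*(q_a\nu_b)=J_a(b)\,q_{a^{-1}}\nu_{ab},\qquad J_a(b)\,J_{a^{-1}}(ab)=1 .
\end{equation}

\begin{prop}\label{p:plane}
If $\nu$ has an $\eps$-system for every $\eps>0$, then almost every $\nu_b$ is the sum of an atomic and an absolutely continuous measure.
\end{prop}

\begin{proof}
Affine maps respect the Lebesgue decomposition, so \eqref{e:fiber} also holds for the singular continuous parts of the $\nu_b$. If these have positive total mass, their normalized integral again has $\eps$-systems for all $\eps$. We may thus assume that all $\nu_b$ are singular and have no atoms, and we derive a contradiction.

\paragraph{Step 1: The potential is finite.} For $z=(b,u)$ let $U(z)=\int|u'-u|^{-1}d\nu_b(u')$. We claim that $U<\infty$ almost everywhere. Put $k_r(w)=1/\max\{|w|,r\}$. Let $\sigma_{z,r}$ be the distribution of $w=u'-u$ under the probability measure proportional to $k_r(u'-u)\,d\nu_b(u')$. It does not charge $0$. Fix an $\eps$-system and put $h_r(a,z)=\int p_a\,d\sigma_{z,r}$.

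Consider a $q_a\nu$-typical point $z$ with $U(z)=\infty$. The measure $\sigma_{z,r}$ is an average of normalized restrictions of $\nu_b$ to discs centered at $u$. As $r\to0$, the weight moves to arbitrarily small discs. By the Lebesgue--Besicovitch differentiation theorem, replacing $\nu_b$ by $q_a\nu_b$ changes $\sigma_{z,r}$ by $o(1)$ in norm. By \eqref{e:fiber} we get $U(az)=\infty$, and the same statement holds at $az$ for $q_{a^{-1}}$. With $x=|\gamma_aw|/|w|$ and $y=k_r(\gamma_aw)/k_r(w)$ it follows that
\[
h_r(a^{-1},az)=\frac{\int xy\,d\sigma_{z,r}}{\int y\,d\sigma_{z,r}}+o(1).
\]
Since $y$ lies between $1$ and $1/x$, we have $y\le1+1/x$ and $xy\ge1-1/x$. So the quotient is at least $1-2h_r(a,z)$, and
\[
\liminf_{r\to0}\bigl(2h_r(a,z)+h_r(a^{-1},az)\bigr)\ge1 .
\]
Integrate against $q_a\nu$ over $\{U=\infty\}$ and sum over $a$. Fatou's lemma and (i)--(iii) give $\nu(U=\infty)-\eps\le3\eps$. This proves the claim.

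\paragraph{Step 2: Equalizing the energy.} Fix an $\eps$-system with $\eps=\frac1{100}$. By inner regularity there are finitely many disjoint compact sets $E_i$, with union $E$, such that:
\begin{itemize}
\item $\nu(E)\ge1-\eps$, and $U$ is bounded on $E$;
\item $\nu_b$ has infinite density at every point of the section $E_b$, so that $E_b$ has area zero;
\item the function $\bar q_a$, equal to $\sup_{E_i}q_a$ on $E_i$, satisfies $\sum_a\bar q_a\le2$ and $\sum_a\bar q_a\,p_a(w)\le2\eps$ for all $w$.
\end{itemize}
We use the Fourier transform $\hat\eta(k)=\int e^{i\det(k,u)}d\eta(u)$, for which $\widehat{\gamma_*\eta}(\gamma k)=\hat\eta(k)$. For $0<r\le\frac12$ consider the Bessel kernel
\[
\kappa_r(w)=\frac{e^{-|w|/r}}{2\pi r|w|},\qquad\hat\kappa_r(k)=(1+r^2|k|^2)^{-1/2}.
\]
For functions $f,g$ on $E$, extended by zero, let
\begin{align*}
Q_b(f,g)&=\iint\kappa_r(u-u')f(b,u)g(b,u')\,d\nu_b(u)\,d\nu_b(u')\\
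&=\frac1{4\pi^2}\int\widehat{f\nu_b}\;\overline{\widehat{g\nu_b}}\;\hat\kappa_r\,dk
\end{align*}
and $Q=\int Q_b\,dm$. We abbreviate $Q(f)=Q(f,f)$. Let $A_r(b)$ be the total area of the squares of the $r$-grid that meet $E_b$. These functions are uniformly bounded and tend to $0$ pointwise as $r\to0$. Since $\kappa_r(u-u')\ge c/r^2$ for $u,u'$ in the same square, Cauchy--Schwarz gives for $f\ge0$
\begin{equation}\label{e:mass}
\Bigl(\int f\,d\nu_b\Bigr)^2\le C A_r(b)\,Q_b(f).
\end{equation}

Consider $\Phi(f)=2\int_E\log f\,d\nu-Q(f)$ on positive functions with integrable logarithm and $Q(f)<\infty$. The function $1$ is admissible because $U$ is bounded on $E$, and $\Phi$ is bounded above by \eqref{e:mass}. Choose $f=f_r$ with $\Phi(f)\ge\sup\Phi-r^2$. Passing to the best scalar multiple, we have $Q(f)=\nu(E)\le1$. For $|h|\le1$ and $|t|\le\frac12$,
\[
r^2\ge\Phi\bigl((1+th)f\bigr)-\Phi(f)\ge2t\Bigl(\int_Eh\,d\nu-Q(f,hf)\Bigr)-3t^2 .
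\]
Taking $t=\pm r$ we find, for every bounded Borel function $h$,
\begin{equation}\label{e:sink}
\Bigl|Q(f,hf)-\int_Eh\,d\nu\Bigr|\le2r\sup|h| .
\end{equation}
With $h=A_r$, \eqref{e:mass} and \eqref{e:sink} show that
\begin{equation}\label{e:small}
\int\Bigl(\int f\,d\nu_b\Bigr)^2dm(b)\to0\qquad(r\to0).
\end{equation}

\paragraph{Step 3: The pieces decouple.} Define $Q^a$ like $Q$, with the multiplier $p_a\hat\kappa_r$ in place of $\hat\kappa_r$. The derivatives of order $n$ of both multipliers are $O(|k|^{-n})$, uniformly in $r$. So away from $0$ their kernels are $O(|w|^{-2})$, uniformly in $r$ (\cite{St}, VI.4.4). The sets $E_i$ are at positive distance from each other. By \eqref{e:small}, all mixed terms $Q(\one_{E_i}f,\one_{E_j}f)$ and $Q^a(\one_{E_i}f,\one_{E_j}f)$ with $i\ne j$ therefore tend to $0$. Put $g_a=\bar q_a^{1/2}f$. As $\bar q_a$ is constant on each $E_i$, we obtain
\begin{equation}\label{e:dec}
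\sum_aQ(g_a)\le2+o(1),\qquad\sum_aQ^a(g_a)\le2\eps+o(1).
\end{equation}

\paragraph{Step 4: The contradiction.} For $b\in B_a$ put $\eta_{a,b}=g_a\nu_b$ and $\eta'_{a,b}=J_a(b)^{1/2}\,a^{-1}_*\eta_{a^{-1},ab}$. We estimate
\[
I_a=\int_{B_a}\iint\kappa_r(u-u')\,d\eta_{a,b}(u)\,d\eta'_{a,b}(u')\,dm(b)
\]
in two ways. With $k'=\gamma_ak$ we have $|\hat\eta'_{a,b}(k)|=J_a(b)^{1/2}|\hat\eta_{a^{-1},ab}(k')|$. As functions of $|k|$, $\hat\kappa_r(k)$ decreases and $|k|\hat\kappa_r(k)$ increases. Hence
\[
\hat\kappa_r(k)^2\le\hat\kappa_r(k)\,\hat\kappa_r(k')\cdot
\begin{cases}p_a(k)&\text{if }|k'|\le|k|,\\ p_{a^{-1}}(k')&\text{if }|k'|>|k|.\end{cases}
\]
Plancherel's formula and Cauchy--Schwarz give
\[
I_a\le\bigl(Q^a(g_a)\,Q(g_{a^{-1}})\bigr)^{1/2}+\bigl(Q(g_a)\,Q^{a^{-1}}(g_{a^{-1}})\bigr)^{1/2}.
\]
By \eqref{e:dec}, $\sum_aI_a\le4\sqrt\eps+o(1)=0.4+o(1)$.

For the lower bound define, $q_a\nu$-almost everywhere on $E\cap a^{-1}E$,
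\[
G_a(z)=\frac{f(az)}{f(z)}\Bigl(\frac{q_a(z)}{J_a(b)\,q_{a^{-1}}(az)}\Bigr)^{1/2},
\]
and let $D_a$ be the set where $G_a\ge1$. Since $G_a(z)G_{a^{-1}}(az)=1$, (i) and (ii) imply
\[
\sum_a\int_{D_a}q_a\,d\nu\ge\frac12\sum_a\int_{E\cap a^{-1}E}q_a\,d\nu\ge\frac{1-3\eps}2 .
\]
By \eqref{e:fiber} and $\bar q_{a^{-1}}\ge q_{a^{-1}}$ we have $\eta'_{a,b}\ge\one_{D_a}G_a\,q_a^{1/2}f\nu_b\ge\one_{D_a}q_a^{1/2}f\nu_b$. The kernel $\kappa_r$ is positive, so Step 3 and \eqref{e:sink} give
\begin{align*}
I_a&\ge\sum_iQ(\one_{E_i}f,\one_{E_i\cap D_a}q_af)\\
&=Q(f,\one_{D_a}q_af)+o(1)=\int_{D_a}q_a\,d\nu+o(1).
\end{align*}
Thus $\sum_aI_a\ge0.485+o(1)$, a contradiction.
\end{proof}

\section{Averaging Operators on Schreier Graphs}\label{s:schreier}
\subsection{A Space Containing All Rational Orbits}
Let $Z$ be the set of tuples $(x,u,v_2,\dots,v_d)\in X\times(\RR^2)^d$ in which $u$ represents $\hol(x)$, modulo translation by the lattice $\Lambda\subset(\RR^2)^d$. Locally $u$ can be chosen continuously in $x$, and this makes $Z$ a flat bundle of affine spaces over $X$. The group $\Gamma$ acts by the homeomorphisms
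\[
(x,u,v_2,\dots,v_d)\mapsto(\gamma x,\gamma u,\gamma^{(2)}v_2,\dots,\gamma^{(d)}v_d).
\]
The rational points embed equivariantly by $P\mapsto(P,u,u^{(2)},\dots,u^{(d)})$. Forgetting $x$ gives an equivariant map to the torus $\mathbb T=(\RR^2)^d/\Lambda$.

The choice $u=\iota(x)$ identifies $Z$ with the Borel set $\iota(X)\times(\RR^2)^{d-1}$. In these coordinates $\gamma$ acts over $x$ as the affine map $(\gamma,t(\gamma,x))\in\Gamma\ltimes\Lambda$ of $(\RR^2)^d$. In particular it preserves Lebesgue measure.

\begin{prop}\label{p:rigid}
Let $\mu$ be a weight and let $\alpha$ be a finite measure on $Z$ whose projection to $X$ has no atoms. Then $\cA_\mu(\alpha)\le\fb(\mu)|\alpha|$.
\end{prop}

\begin{proof}
Suppose that $\cA_\mu(\alpha)>\beta|\alpha|$ with $\beta>\fb(\mu)$.

\paragraph{Step 1: A reversible Markov chain.} Let $\nu_0=\sum c_\gamma\gamma_*\alpha$ with summable $c_\gamma>0$. Let $\pi$ be its Koopman representation, $T=\pi(\mu)$ and $\Psi(f)=\langle Tf,f\rangle-\beta\|f\|^2$. There is an $f_0\ge0$ with $\Psi(f_0)>0$. Put $f_{n+1}=\min\{f_n,Tf_n/\beta\}$. With $g=f_n-f_{n+1}\ge0$ we have
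\[
\Psi(f_{n+1})-\Psi(f_n)=\beta\|g\|^2+\langle Tg,g\rangle\ge0 .
\]
So the decreasing limit $f$ is nonzero and satisfies $Tf\ge\beta f$. We replace $\alpha$ by $f^2\nu_0$, which satisfies the same assumptions.

Put $f_\gamma=\pi(\gamma^{-1})f$ and $\omega_\gamma=\mu(\gamma)ff_\gamma\,\nu_0$. Then $\gamma_*\omega_\gamma=\omega_{\gamma^{-1}}$. The measure $\nu=\sum\omega_\gamma=(f\,Tf)\nu_0$ is equivalent to $\alpha$, and we scale $f$ so that $|\nu|=1$. We obtain a reversible Markov chain $z_n=\gamma_nz_{n-1}$ with stationary measure $\nu$. At $z$ it chooses $\gamma$ with probability
\begin{equation}\label{e:trans}
\frac{\mu(\gamma)f_\gamma(z)}{Tf(z)}\le\beta^{-1}\mu(\gamma)\,e^{c(\gamma,z)},\qquad c(\gamma,z)=\log\frac{f_\gamma(z)}{f(z)} .
\end{equation}
Let $a_n\in\Gamma\ltimes\Lambda$ be the affine map used in step $n$. It lies in a fixed finite set $S$. Put $g_n=\gamma_n\cdots\gamma_1$ and $D=\max_{\supp\mu}\ell$.

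We have $c(\gamma^{-1},\gamma z)=-c(\gamma,z)$, and $c$ is integrable because $|c|ff_\gamma\le f^2+f_\gamma^2$. Let $c_n=\sum_{i\le n}c(\gamma_i,z_{i-1})$. By the ergodic theorem $c_n/n$ converges almost surely. As for every stationary Markov chain, the invariant limit has the form $\bar c(z_0)=\bar c(z_1)$. Reversibility gives $\EE|\bar c|=\EE[c(\gamma_1,z_0)\operatorname{sgn}\bar c(z_0)]=0$.

Fix $\eps_0>0$ with $e^{2\eps_0}\theta(\mu)<\beta$, and call a path of length $n$ \emph{good} if $|c_n|\le\eps_0n$. This property is invariant under reversal and has probability tending to $1$. By \eqref{e:trans}, for all $w\ne0$,
\begin{equation}\label{e:good}
\EE\bigl[\one_{\rm good}\,p_{g_n}(w)\bigm|z_0\bigr]\le\beta^{-n}e^{\eps_0n}\theta(\mu)^n\le e^{-\eps_0n}.
\end{equation}
Let $\nu^k$ be the image of $\nu$ under $z\mapsto y=(u,v_2,\dots,v_k)$, where $1\le k\le d$. Let $q_a(y)$ be the conditional probability, given $y_0=y$, that the path is good and $a_n\cdots a_1=a$. For any $\eps>0$ and large $n$ this is an $\eps$-system for $\nu^k$. So Proposition \ref{p:plane} applies to each $\nu^k$.

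\paragraph{Step 2: The conjugates grow more slowly.} Condition the process on any shift-invariant event of positive probability, and put $\chi_j=\lim\frac1n\EE\log\|g_n^{(j)}\|$. We claim that $\chi_j<\chi_1$ for $j\ge2$. By \eqref{e:good}, $\|g_n\|\ge e^{\eps_0n/2}$ with probability tending to $1$, so $\chi_1>0$.

The broken geodesic through $o,g_1^{-1}o,\dots,g_n^{-1}o$ has length at most $nD$. Its orthogonal projection to the line through $o$ and $g_n^{-1}o$ covers the segment between these points. At distance at least $R$ from the line, the projection contracts lengths by the factor $1/\cosh R$. So a part of the segment of length at least $\ell(g_n)-nD/\cosh R$ lies within $R+D$ of $\Gamma o$. There $\|\varphi_j'\|\le1-\eps_R$ for some $\eps_R>0$, by compactness. Applying $\varphi_j$ to the segment gives
\[
\ell(g_n^{(j)})\le C+\ell(g_n)-\eps_R\bigl(\ell(g_n)-nD/\cosh R\bigr).
\]
Choosing $R$ with $D/\cosh R<2\chi_1$ proves the claim.

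\paragraph{Step 3: Absolute continuity in $u$.} We show by induction on $k$ that the conditional measures of $u$ given $(v_2,\dots,v_k)$ are absolutely continuous. By Proposition \ref{p:plane} it suffices to exclude atoms. For $k=1$ this is our hypothesis.

Let $k\ge2$, and suppose that with positive probability $u_0$ is an atom of its conditional measure. This event is shift-invariant, because \eqref{e:fiber} uses only (i) and hence applies to single steps. We condition on it. The process remains stationary, and the conditional measures of $u$ given $(v_2,\dots,v_{k-1})$ remain absolutely continuous. We will show that $\chi_1\le\chi_k$, contradicting Step 2.

Let $H$ denote Shannon entropy and $I$ mutual information. Since $y_l=a_l\cdots a_1y_0$, the sequence $H_l=H(a_1,\dots,a_l\mid y_0)$ is subadditive. Put $h=\lim H_l/l=\inf H_l/l$. Number the atoms of each conditional measure in a Borel way, and let $j(y)$ be the number of $u$. Given $\eps>0$, choose $J$ such that $j(y_0)\ge J$ has probability less than $\eps$. Fix $l$. Let $\zeta_i$ consist of the following data at time $il$: the vectors $v_2,\dots,v_{k-1}$, the square of a dyadic grid that contains $v_k$, and $\min\{j,J\}$. If the grid is fine enough, martingale convergence gives
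\[
H(a_1,\dots,a_l\mid\zeta_0)\le H_l+\eps l\log|S|+1 .
\]
The image of a square under an affine map with linear part $g\in\SL_2(\RR)$ meets at most $C\|g\|$ squares of the grid. Hence
\[
H(\zeta_1\mid\zeta_0,a_1,\dots,a_l)\le\EE\log\|g_l^{(k)}\|+\log(CJ).
\]
Put $I_n=I(y_0;a_1,\dots,a_{nl}\mid\zeta_0)=H(a_1,\dots,a_{nl}\mid\zeta_0)-H_{nl}$. The chain rule and stationarity give
\begin{equation}\label{e:upinfo}
I_n/n\le H_l-lh+\eps l\log|S|+1+\EE\log\|g_l^{(k)}\|+\log(CJ).
\end{equation}

On the other hand, $u_0$ lies in the set $\Sigma=\iota(X)\cap(a_{nl}\cdots a_1)^{-1}\iota(X)$, whose area is at most $C/\|g_{nl}\|$. Given $\zeta_0$, the variable $u_0$ has a density $\psi$, since $\zeta_0$ adds only countable information to $(v_2,\dots,v_{k-1})$. Choose $L$ such that $\psi(u_0)>L$ has probability less than $\eps$, and let
\[
F=\one_{\{u_0\in\Sigma,\ \psi(u_0)\le L\}}\log\|g_{nl}\| .
\]
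Let $\EE'$ be the expectation when $y_0$ and $(a_1,\dots,a_{nl})$ are made conditionally independent given $\zeta_0$. Then $\EE'e^F\le1+CL$. The variational inequality for relative entropy gives
\[
I_n\ge\EE F-\log\EE'e^F\ge\EE\log\|g_{nl}\|-\eps nlD-\log(1+CL).
\]
Compare this with \eqref{e:upinfo}. Letting $n\to\infty$, then dividing by $l$ and letting $l\to\infty$, we get $\chi_1-\eps D\le\chi_k+\eps\log|S|$. As $\eps$ is arbitrary, this is the desired contradiction.

\paragraph{Step 4: Fourier analysis.} Write $\alpha=\alpha_1+\alpha_2$ with $\alpha_1$ absolutely continuous and $\alpha_2$ singular with respect to Lebesgue measure on $Z$. The two parts live on complementary invariant sets, so $\cA_\mu(\alpha)=\cA_\mu(\alpha_1)+\cA_\mu(\alpha_2)$.

Let $\alpha_1$ have density $F^2$ with $F\ge0$, and let $\hat F(x,k_2,\dots,k_d)$ be the unitary Fourier transform of $F$ in $v_2,\dots,v_d$. The translations $t(\gamma,x)^{(j)}$ affect only its phase. By Plancherel's formula, $\cA_\mu(\alpha_1)\le\cA_\mu(|\hat F|^2dx\,dk)$, where now $\gamma$ acts linearly on $k_j$ by $\gamma^{(j)}$. Projecting to $\PP^1(\RR)^{d-1}$ and using Lemma \ref{l:proj}, we get $\cA_\mu(\alpha_1)\le\|\pi_X(\mu)\|\,|\alpha_1|$.

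By Step 3, $\alpha_2\ll du\times m'$ for a singular measure $m'$ on $(\RR^2)^{d-1}$. Let $\bar\alpha$ be the image of $\alpha_2$ in $\mathbb T$, and let $W=\RR^2$ act on $\mathbb T$ by translating $u$. Convolve $\bar\alpha$ with a Gaussian on $W$ and take a positive combination of all $\Gamma$-translates. This gives a finite measure $\bar\nu\gg\bar\alpha$ which is quasi-invariant under $\Gamma\ltimes W$ and singular to Haar measure.

A nontrivial character of $\mathbb T$ is given by the conjugates of a nonzero vector in $K^2$, so it is nontrivial on $W$. Hence every finite $W$-invariant measure is a Haar measure, and the Koopman representation $\bar\pi$ on $L^2(\bar\nu)$ has no nonzero $W$-invariant vector. Write $\bar\alpha=G^2\bar\nu$ with $G\ge0$. Let $\sigma$ be the spectral measure of $G$ for $W$, the characters of $W$ being written as $e^{i\det(k,\cdot)}$. It lives on $\RR^2-\{0\}$ and has mass $|\alpha_2|$. The spectral measure of $\bar\pi(\gamma)G$ is $\gamma_*\sigma$, so $\langle\bar\pi(\gamma)G,G\rangle\le\cA(\gamma_*\sigma,\sigma)$ by Cauchy--Schwarz. Lemma \ref{l:vector} now yields
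\[
\cA_\mu(\alpha_2)\le\cA_\mu(\bar\alpha)\le\cA_\mu(\sigma)\le\theta(\mu)|\alpha_2| .
\]
Altogether $\cA_\mu(\alpha)\le\fb(\mu)|\alpha|$, contrary to our assumption.
\end{proof}

\subsection{Sequences of Orbits}
For an orbit $Y\subset X$ let $\pi_Y$ be the representation on $\ell^2(Y)$. Thus $\pi_Y(\mu)$ is a weighted adjacency operator of the Schreier graph of $Y$.

\begin{prop}\label{p:key}
If $Y_1,Y_2,\dots$ are distinct orbits of rational points and $\mu$ is a weight, then $\limsup_n\|\pi_{Y_n}(\mu)\|\le\fb(\mu)$.
\end{prop}

\begin{proof}
Compactify each of the $d-1$ planes in the fibers of $Z$ by its line at infinity. This gives a compact metrizable $\Gamma$-space $\bar Z$ over $X$. We first extend Proposition \ref{p:rigid} to $\bar Z$. By additivity we may assume that the measure lives on the invariant set where $v_j$ is a point $\xi_j$ at infinity exactly for $j$ in a given set $J$. For $j\in J$ adjoin a new coordinate $v_j\in\RR^2$, on which $\gamma$ acts by $\gamma^{(j)}v_j+t(\gamma,x)^{(j)}$. Distribute these coordinates independently, according to the images of the $\vartheta_{\xi_j}$ under $g\mapsto g\binom R0$. These images are rotations of one absolutely continuous measure dilated by $R$. As $R\to\infty$, a fixed translation therefore changes them by $o(1)$ in norm, uniformly in $\xi_j$. By \eqref{e:reiter} and \eqref{e:lift} the loss in $\cA_\mu$ is arbitrarily small. Forgetting the $\xi_j$ gives a measure on $Z$ with the same projection to $X$, and the extension follows.

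Now choose probability measures $\alpha_n$ on $Y_n\subset\bar Z$ with $\cA_\mu(\alpha_n)\ge\|\pi_{Y_n}(\mu)\|-1/n$. Passing to a subsequence that realizes the upper limit, we may assume $\alpha_n\to\alpha$ weakly. Let $F\subset X$ be the union of the orbits of the atoms of the projection of $\alpha$. Write $\alpha=\alpha'+\alpha''$, where $\alpha'$ is the part over the countable set $F$.

Exhaust $F$ by finite sets $F_k$. Let $U_k\subset\bar Z$ be the part over the $r_k$-neighborhood of $F_k$. We choose $r_k$ such that $\alpha(\partial U_k)=0$ and $\alpha|_{U_k}\to\alpha'$ in norm. For $z\in U_k$ let $w(z)$ be the holonomy of the shortest segment from $F_k$ to the base point of $z$. If $r_k$ is small enough, then $w(\gamma z)=\gamma w(z)$ whenever $z,\gamma z\in U_k$ and $\gamma\in\supp\mu$.

Each $F_k$ meets only finitely many $Y_n$. Let $k=k(n)$ tend to infinity so slowly that $Y_n\cap F_k=\emptyset$ for large $n$, and that $\alpha_n'=\alpha_n|_{U_k}$ and $\alpha_n''=\alpha_n-\alpha_n'$ converge weakly to $\alpha'$ and $\alpha''$. Then
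\[
\cA_\mu(\alpha_n)=\cA_\mu(\alpha_n')+\cA_\mu(\alpha_n'')+2\sum_\gamma\mu(\gamma)\,\cA(\gamma_*\alpha_n',\alpha_n'').
\]
Since $w\ne0$ on $Y_n\cap U_k$, the first term is at most $\theta(\mu)|\alpha_n'|$ by Lemma \ref{l:vector}. By semicontinuity the second has upper limit at most $\cA_\mu(\alpha'')\le\fb(\mu)|\alpha''|$. The third tends to $0$, because $\gamma_*\alpha'$ and $\alpha''$ are mutually singular.
\end{proof}

\section{Veech Groups with $\delta$ Close to $\delta_X$}\label{s:main}
Parts a) and c) of Theorem \ref{thmA} are Propositions \ref{p:lower} and \ref{p:lyap}. For part b) it remains to pass from operator norms to critical exponents, uniformly in $P$.

\begin{proof}[Proof of Theorem \ref{thmA} b)]
Fix $s>s_1>s_2>\delta_X$. If $\delta(P)>s$, then $\Gamma_P$ is non-elementary and contains a hyperbolic element $\gamma$. Since $(\gamma-1)\iota(P)\in\Lambda$, the point $P$ is rational. So it suffices to show $\delta(P_n)\le s$ for large $n$ whenever the $P_n$ are rational points with distinct orbits $Y_n$.

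First we bound $\fb$. Let $\mu\le e_{s_1}$ be a weight and $F\in C_c(\HH^{d-1})$. The coefficient $\langle\pi_X(\gamma)F,F\rangle$ vanishes unless $\gamma^{(2)},\dots,\gamma^{(d)}$ lie in a bounded set. By Lemma \ref{l:conv},
\[
\|\pi_X(\mu)^nF\|^2\le C_F\,C_0^{2n}\sum_\gamma e_{s_2}(\gamma)\prod_{j\ge2}\|\gamma^{(j)}\|^{-1}.
\]
The sum is finite, so the spectral measure of $F$ is supported in $[-C_0,C_0]$. Such $F$ are dense, hence $\|\pi_X(\mu)\|\le C_0$. Thus $\fb(\mu)\le C_1:=\max\{C_0,\theta(e_{s_1})\}$. By homogeneity,
\begin{equation}\label{e:tail}
\fb(\mu)\le C_1e^{-(s-s_1)R}\qquad\text{for all weights }\mu\le e_s\one_{\{\ell\ge R\}} .
\end{equation}

Next we factor the elements of $\Gamma$. Remove from $\HH$ an invariant family of open horoballs at the cusps, with disjoint closures and not containing $o$. The remaining set $\HH_0$ lies within some distance $D$ of $\Gamma o$. Fix $R>2D$. Given $\gamma$, mark points $\tau_0=o,\tau_1,\dots,\tau_k$ on the segment from $o$ to $\gamma o$: the point $\tau_i$ is the first point of $\HH_0$ at distance at least $R$ beyond $\tau_{i-1}$, and we stop when $\rho(\tau_k,\gamma o)<R$. Choose $g_i\in\Gamma$ with $g_0=1$ and $\rho(g_io,\tau_i)\le D$. With $\gamma_i=g_{i-1}^{-1}g_i$ we get $\gamma=\gamma_1\cdots\gamma_k\eta$, where
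\[
\ell(\eta)\le R+D,\qquad\ell(\gamma_i)\ge R-2D,\qquad\sum_i\ell(\gamma_i)\le\ell(\gamma)+2Dk .
\]
Let $A$ be the set of all factors $\gamma_i$ that occur, together with their inverses. For each factor, either $\ell(\gamma_i)\le R+2D$, or both $o$ and $\gamma_io$ lie within $R+D$ of the boundary of one horoball. Only finitely many horoballs are that close to $o$. So $A$ is contained in finitely many cosets of cyclic parabolic groups. As $s>\frac12$, the symmetric function $\mu_R=e_s\one_A$ is summable. For a point $P$ with orbit $Y$ the factorization gives
\begin{align*}
\sum_{\gamma\in\Gamma_P}e_s(\gamma)&\le\sum_{k\ge0}e^{2sDk}\sum_{\ell(\eta)\le R+D}\langle\pi_Y(\mu_R)^k\one_{\eta P},\one_P\rangle\\
&\le C_R\sum_{k\ge0}\bigl(e^{2sD}\|\pi_Y(\mu_R)\|\bigr)^k .
\end{align*}
Choose $R$ with $C_1e^{-(s-s_1)(R-2D)}<\frac13e^{-2sD}$, and then a weight $\mu\le\mu_R$ with $\|\mu_R-\mu\|_{\ell^1}<\frac13e^{-2sD}$. By Proposition \ref{p:key} and \eqref{e:tail}, $\|\pi_{Y_n}(\mu_R)\|<e^{-2sD}$ for large $n$. Then the series converges, and $\delta(P_n)\le s$.
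\end{proof}

\section{Limit Sets and Orbits of Rational Points}\label{s:orbits}
Both parts of Theorem \ref{thmB} come from following the conjugates of a point along its orbit.

\begin{proof}[Proof of Theorem \ref{thmB} a)]
The group $\Gamma_P$ has infinite index in $\Gamma$, and a finitely generated Fuchsian group of the first kind is a lattice. So it suffices to show that the limit set of $\Gamma_P$ is $\partial\HH$. Otherwise there is a half-plane $\Omega\subset\HH$ in which no two distinct points are $\Gamma_P$-equivalent.

For a ray $c$ from $o$ choose $g_n\in\Gamma$ such that $g_no$ is an orbit point nearest to $c(n)$, with $g_0=1$. The distance to $\Gamma o$ is integrable on $\Gamma\backslash\HH$, so $\rho(c(n),g_no)=o(n)$ for almost every ray. With (F3) we get, almost surely,
\[
\max_{i\le n}\ell(g_i^{-1}g_{i-1})=o(n),\qquad\max_{i\le n}\ell\bigl((g_n^{-1}g_i)^{(j)}\bigr)\le\lambda_jn+o(n).
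\]
By Egorov's theorem all these estimates hold uniformly on a set $\Theta$ of rays of positive measure. We can take the endpoints of $\Theta$ in a compact subarc of the open arc at infinity of $\Omega$. Then $g_no\in\Omega$ for all rays in $\Theta$ and all large $n$.

Put $P_i=g_i^{-1}P$. By \eqref{e:coc},
\[
\iota(P_n)=g_n^{-1}\iota(P)+\sum_{i=1}^ng_n^{-1}g_i\;t(g_i^{-1}g_{i-1},P_{i-1}).
\]
Lemma \ref{l:coord} gives $|\iota(P_n)^{(j)}|\le e^{\lambda_jn/2+o(n)}$ for $j\ge2$. Hence $P_n$ takes at most $e^{\lambda(X)n+o(n)}$ values on $\Theta$. On the other hand, each value of $g_no$ accounts for a set of rays of measure at most $e^{-n+o(n)}$, so there are at least $e^{n-o(n)}$ such values. Since $\lambda(X)<1$, we find $g,g'$ with $g^{-1}P=g'^{-1}P$ such that $go$ and $g'o$ are distinct points of $\Omega$. Then $g'g^{-1}\in\Gamma_P$ maps one to the other, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} b)]
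By Proposition \ref{p:lyap}, infinitely many $\gamma$ have $\gamma^{(2)}$ in a bounded set. So the Zariski dense group $\{\gamma^{(2)}\mid\gamma\in\Gamma\}$ is not discrete, and therefore it is dense in $\SL_2(\RR)$. By compactness of the circle there is a finite set $F\subset\Gamma$ such that every $v\in\RR^2$ satisfies $|\gamma^{(2)}v|\le\frac12|v|$ for some $\gamma\in F$. By \eqref{e:coc} and Lemma \ref{l:coord}, for every rational point $P$ there is a $\gamma\in F$ with
\[
|\iota(\gamma P)^{(2)}|\le\tfrac12|\iota(P)^{(2)}|+C,
\]
where $C>0$ depends only on $X$. Iterating, we find a point $Q\in\Gamma P$ with $|\iota(Q)^{(2)}|\le3C$. If $N(P)=N$, then $(\iota(Q),\iota(Q)^{(2)})$ is a point of the lattice $N^{-1}\Lambda$ in a fixed bounded subset of $\RR^4$. Hence there are $O(N^4)$ orbits of denominator $N$.
\end{proof}

\end{document}
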